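# Self-affine measures dissonate with every exact-dimensional measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a self-affine measure on $\mathbb R^d$, $d\ge2$, whose linear parts generate a Zariski dense subgroup of $\mathrm{PGL}_d(\mathbb R)$. We prove that $\dim(\mu*\nu)=\min\{d,\dim\mu+\dim\nu\}$ for every exact-dimensional measure $\nu$. No separation, domination or arithmetic condition is needed, and $\nu$ need not have any dynamical structure. An example shows that exact dimensionality cannot be dropped.

## 1. Introduction

Let $\varphi_u(x)=A_ux+b_u$, $u\in\Lambda$, be finitely many invertible affine contractions of $\mathbb R^d$, $d\ge 2$. Given positive weights $p_u$ with sum one, let $\mu=\sum_up_u\,\varphi_u\mu$ be the self-affine measure.

A probability measure is *exact dimensional* if its local dimension exists and is constant almost everywhere. Every self-affine measure is exact dimensional (Feng [F]). We write $\dim_H$ for the lower Hausdorff dimension of a measure. Our only hypothesis on $\mu$ is:

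> **(Z)** The images of the $A_u$ generate a Zariski dense subgroup of $\mathrm{PGL}_d(\mathbb R)$.

For $d=2$, this is equivalent to strong irreducibility together with proximality, called total irreducibility and hyperbolicity in [P1].

### Previous results

Pyörälä [P1] considered two planar self-affine measures with $\dim\mu\ge\dim\nu$, both irreducible, dominated and strongly separated. He proved that
$$\dim_H(\mu*\nu)<\min\{2,\dim\mu+\dim\nu\}$$
forces $\dim\mu>1>\dim\nu$ and an arithmetic relation between eigenvalues. Assuming only (Z) and exponential separation for both systems, he obtained the lower bound $\min\{1,\dim\mu\}+\min\{1,\dim\nu\}$.

In [P2] he proved the expected dimension formula, known as *dissonance*, for suitable self-conformal measures convolved with Ahlfors regular or self-conformal measures. He suggested there that self-conformal measures might dissonate with all exact-dimensional measures. Algom, Rodriguez Hertz and Wang [ARW] proved absolute continuity for such convolutions on the line, when one factor is nonlinear and the dimensions sum to more than one. In the other direction, Morris and Sert [MS2] constructed strongly irreducible self-affine sets with small sumsets and no arithmetic resonance.

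For projections, Bárány, Käenmäki and Kolossváry [BKK], extending [BHR], treated every projection onto a line under exponential separation, strong irreducibility and proximality. Li, Pan and Zhang [LPZ] treated projections of every rank without separation, for Furstenberg-almost every kernel.

### New results

Say that $\nu$ has *local dimensions within $\delta$ of $\beta$* if its lower and upper local dimensions lie in $[\beta-\delta,\beta+\delta]$ almost everywhere. Throughout, $\beta\in[0,d]$.

**Theorem A.** *Let $\mu$ be a self-affine measure on $\mathbb R^d$ satisfying (Z). For every exact-dimensional probability measure $\nu$ on $\mathbb R^d$, the measure $\mu*\nu$ is exact dimensional and*
$$\dim(\mu*\nu)=\min\{d,\dim\mu+\dim\nu\}.$$
*More generally, for each $\varepsilon>0$ there is $\delta>0$ such that*
$$\dim_H(\mu*\nu)\ge\min\{d,\dim\mu+\beta\}-\varepsilon$$
*whenever $\nu$ has local dimensions within $\delta$ of $\beta$.*

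In the plane, this shows that the dimension drop considered in [P1] never occurs. It also removes separation and domination, and replaces all hypotheses on $\nu$ by exact dimensionality. In particular, irreducibility of one system is enough, which answers a question in [P1].

**Corollary B.**

1. *If $\mu_1,\dots,\mu_m$ are self-affine measures on $\mathbb R^d$ and all but at most one satisfy (Z), then $\dim(\mu_1*\dots*\mu_m)=\min\{d,\sum_k\dim\mu_k\}$.*
2. *If $\mu$ satisfies (Z), then for every linear surjection $\pi:\mathbb R^d\to\mathbb R^k$, the measure $\pi\mu$ is exact dimensional of dimension $\min\{k,\dim\mu\}$.*
3. *Suppose that a compact set $K$ carries self-affine measures satisfying (Z) with dimensions arbitrarily close to $\dim_HK$. Then $\dim_H(K+E)=\min\{d,\dim_HK+\dim_HE\}$ for every nonempty Borel set $E$ with equal Hausdorff and packing dimensions.*

Part 2 replaces "almost every" by "every" in the Zariski dense case of [LPZ]. For $d=2$ it removes separation from the theorem of [BKK] on measures. For $d\ge3$, (Z) is stronger than the algebraic hypothesis of [BKK]. By [LPZ] and [MS1], part 3 applies to attractors with the strong open set condition whose linear parts are Zariski dense in $\mathrm{GL}_d(\mathbb R)$.

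**Proposition C.** *There are a strongly separated, dominated planar self-affine measure $\mu$ satisfying (Z) and a compactly supported measure $\nu$ with $\dim_H(\mu*\nu)<\dim\mu+\dim_H\nu<2$.*

### Method

The main step is Theorem D in Section 4. It computes the mass that an arbitrary exact-dimensional measure gives to boxes aligned with a Furstenberg-typical flag.

Restricted projection theorems for spread-out measures on directions were recently proved in [OS, CSWZ]. As noted in [CSWZ], Furstenberg measures in higher dimensions need not be spread out. We avoid this problem by isolating a single shear coordinate and proving a planar lemma directly.

The idea of playing the fibres of one projection against a nearby projection is due to Wu [W], and is also used in [LPZ]. Section 5 follows the outline of [HS, P1]: work in windows of scales and apply a Marstrand-type argument in one critical direction. The random dilation needed there comes from Li's spectral gap theorem [L].

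## 2. Tools

Logarithms are to base 2. Put $[x]_a=\lfloor2^{\lfloor a\rfloor}x\rfloor$. For vectors this is applied coordinatewise, and a scalar subscript $n$ means $n\mathbf 1$, where $\mathbf 1=(1,\dots,1)$. We write $e_{>k}=e_{k+1}+\dots+e_d$, and define $e_{\le k}$ similarly.

### Information

For a discrete random variable $A$, let $\iota(A\mid B)$ be $-\log\mathbb P(A=a\mid B)$ evaluated at $a=A$. This random variable satisfies the chain rule
$$\iota(A,A'\mid B)=\iota(A\mid B)+\iota(A'\mid A,B).$$
Markov's inequality gives
$$\mathbb P\big(\iota(A\mid B,B')>\iota(A\mid B)+t\big)\le2^{-t}.$$
It also gives $\mathbb P(\iota(A\mid B)>m+t)\le2^{-t}$ if $B$ confines $A$ to $2^m$ values, where $m$ may depend on $B$.

We apply these bounds to polynomially many variables for each value of a parameter $N$. By Borel–Cantelli, the following rules then hold almost surely.

* Extra conditioning increases information by at most $O(\log N)$.
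* Variables that determine each other up to $2^m$ possibilities, given the remaining conditioning, may be exchanged on either side of the bar at a cost $O(m+\log N)$.

For a probability measure $\lambda$ on $\mathbb R^k$, summing over dyadic cubes gives
$$\lambda\big\{y:\lambda(B(y,2^{-m}))>L\,\lambda\{y':[y']_m=[y]_m\}\big\}\le3^k/L.\tag{1}$$
Consequently, if $Y$ has law $\nu$, the lower and upper limits of $\iota([Y]_n)/n$ are almost surely the lower and upper local dimensions of $\nu$ at $Y$.

We write $H$, $I$ and $D$ for Shannon entropy, mutual information and relative entropy.

### Random matrix products

Let $(A_u)$ be any finite family of invertible matrices satisfying (Z). Let $\omega=(\omega_j)$ be independent letters with law $(p_u)$, and let $\sigma$ be the shift. Write
$$g_j=A_{\omega_1}\cdots A_{\omega_j}=K_jD_jL_j^{-1},$$
where $K_j,L_j$ are orthogonal and $D_j$ is diagonal with entries $s_1(g_j)\ge\dots\ge s_d(g_j)>0$. We call $K_j$ and $L_j$ the left and right frames. The following classical facts hold almost surely. See [BQ, Chapters 4 and 10] for (R1) and (R3), and [R, §1] for (R2).

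**(R1)** We have $s_p(g_j)=2^{-\chi_pj+o(j)}$, with constants $\chi_1<\dots<\chi_d$. Put $\kappa_p=\chi_{p+1}-\chi_p$ and $\kappa=\min_p\kappa_p$.

**(R2)** There is an orthogonal matrix $O=O(\omega)$ with
$$|(O^{-1}K_j)_{pq}|\le2^{-|\chi_p-\chi_q|j+o(j)}.$$
Hence, if $|a_p-a_q|\le|\chi_p-\chi_q|j+o(j)$ for all $p,q$, then $[O^{-1}y]_a$ and $[K_j^{-1}y]_a$ determine each other up to $2^{o(j)}$ possibilities.

**(R3)** Fix $1\le i<d$. Put $v=Oe_1\wedge\dots\wedge Oe_i$ and $v_j=v(\sigma^j\omega)$. Then $(\wedge^ig_j)v_j$ is parallel to $v$ and has norm $2^{o(j)}\|\wedge^ig_j\|$. The law of $v$ gives zero mass to every linear hyperplane.

For a full flag $\xi$ and $1\le r\le d$, let $J_r(g,\xi)$ be the norm of the map $\xi_r/\xi_{r-1}\to g\xi_r/g\xi_{r-1}$ induced by $g$. Then
$$\bar J_r(g,\xi)=\ln J_r(g,\xi)-\tfrac1d\ln|\det g|$$
is a nonzero linear functional of the Iwasawa cocycle of the split semisimple group $\mathrm{PGL}_d(\mathbb R)$. We use Li's spectral gap theorem [L, Theorem 1.4] in the quantitative, Dolgopyat-type form in which it is proved in [L, §4].

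**(R4)** There are $C>0$ and $\rho<1$ such that
$$\big|\mathbb E\,e^{\mathrm ib\bar J_r(g_j,\xi)}f(g_j\xi)\big|\le C|b|^C\rho^j\big(\|f\|_\infty+\operatorname{Lip}f\big)$$
for all real $b$ with $|b|\ge C$, all $j$ and $\xi$, and all Lipschitz functions $f$ on the flag variety.

**Lemma 1.** *There are $c_*\in(0,1/4)$ and $C>0$ with the following property for large $j$. Let $h=\lfloor c_*j\rfloor$, let $B',B''$ be products of $h$ of the matrices $A_u$, and let $\xi$ be a flag. Every interval $\mathcal I$ of length at least $2^{-h}$ satisfies*
$$\mathbb P\big(\ln J_r(B'g_{j-2h}B'',\xi)\in\mathcal I\big)\le j^C|\mathcal I|.$$

*Proof.* We have
$$\bar J_r(B'gB'',\xi)=\bar J_r(B',gB''\xi)+\bar J_r(g,B''\xi)+\bar J_r(B'',\xi).$$
Apply (R4) to $f=e^{\mathrm ib\bar J_r(B',\cdot)}$, whose Lipschitz constant is at most $|b|C^h$. If $c_*$ is small, the characteristic function $\phi$ of $\bar J_r(B'g_{j-2h}B'',\xi)$ satisfies $|\phi(b)|\le2^{-h}$ for $C\le|b|\le2^h$.

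By Esseen's concentration inequality, this variable lies in $\mathcal I$ with probability
$$O\Big(|\mathcal I|\int_{|b|\le1/|\mathcal I|}|\phi(b)|\,db\Big)=O(|\mathcal I|).$$
Finally, $\det g_{j-2h}$ takes at most $(j+1)^{|\Lambda|}$ values, and we take a union bound over them. ∎

## 3. A planar lemma

Suppose that $x$ has positive dimension and that $z-\theta x$ has dimension less than one. The next lemma says that these two variables cannot be nearly independent if the digits of $\theta$ are unpredictable at most scales.

**Lemma 2.** *For every $\tau\in(0,1)$ there is $\varepsilon>0$ such that, for every $R\ge1$, there are $\eta>0$ and $N_0$ with the following property for $N\ge N_0$.*

*Let $Z=(x,z)$ be finitely valued, with $x,z\in2^{-N}\mathbb Z$ and $0\le x<1$. Let $\theta$ be a real random variable independent of $Z$, and put*
$$w=w(Z,\theta)=z-2^{-N}[\theta x]_N.$$
*Let $E$ be an event on which*

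* *(a) $\iota([x]_k)\ge\tau k-\eta N$ for $0\le k\le N$;*
* *(b) $\iota(w\mid\theta)\le(1-\tau)N$;*
* *(c) $\iota(x)+\iota(w\mid\theta)-\iota(Z)\le\eta N$.*

*Suppose also that*

* *(d) for all real-valued functions $\psi_0,\dots,\psi_{N-1}$,*
$$\mathbb P\Big(E\cap\big\{\#\{l:|\theta-\psi_l(Z,[\theta]_l)|\le2^{-l-R}\}\ge\varepsilon N\big\}\Big)\le N^{-4}.$$

*Then $\mathbb P(E)\le N^{-3}$.*

*Proof.* Suppose that $\mathbb P(E)>N^{-3}$, and let $Q$ be the law of $(Z,\theta)$ conditioned on $E$. Its relative entropy with respect to the original law is at most $3\log N$. The symbol $\iota$ always refers to the original law.

**Step 1: local shapes.** For a finitely supported probability measure $\rho$ on $\mathbb R$, put
$$\rho^t(y)=\int e^{-4^t(y-y')^2/2}\,d\rho(y'),\qquad S_t(\rho,y)(u)=\frac{d}{du}\ln\rho^t(y+2^{-t}u).$$
We regard $S_t(\rho,y)$ as an element of $L^2$ of the standard Gaussian measure. It is unchanged when $\rho$ and $y$ are translated together.

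Let $\mathcal N_t$ be the centred Gaussian of variance $4^{-t}$. The relative de Bruijn identity, which follows from the heat equation by integration by parts (see [V]), reads
$$\frac d{dt}D(\lambda*\mathcal N_t\,\|\,\rho*\mathcal N_t)=\int\|S_t(\lambda,y)-S_t(\rho,y)\|^2\,d\lambda(y).$$
By data processing, the integral of the right side over $t$ is at most $D(\lambda\|\rho)$.

Let $\pi_x$ be the original law of $z$ given $x$, and $\rho_\theta$ the original law of $w$ given $\theta$. Let $\lambda$ and $\lambda'$ be the $Q$-laws of $z$ and $w$ given $(x,\theta)$. They are translates of each other.

By independence and the chain rule, $\mathbb E_QD(\lambda\|\pi_x)\le3\log N$. Condition (c) says that $\log(\pi_x\{z\}/\rho_\theta\{w\})\le\eta N$, so $\mathbb E_QD(\lambda'\|\rho_\theta)\le\eta N+3\log N$. Define
$$\mathcal E_t(Z,\theta)=\|S_t(\pi_x,z)-S_t(\rho_\theta,w)\|.$$
Since $S_t(\lambda,z)=S_t(\lambda',w)$, for large $N$ we obtain
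$$\int\mathbb E_Q\,\mathcal E_t^2\,dt\le3\eta N.\tag{2}$$

**Step 2: shapes detect small translations.** We claim that there is $c_1=c_1(\tau)>0$ such that, $Q$-almost surely, the set $\mathcal B$ of $t\in[0,N]$ satisfying
$$\|S_t(\rho_\theta,w+2^{-t}h)-S_t(\rho_\theta,w)\|\ge c_1|h|\quad\text{for all }|h|\le c_1\tag{3}$$
has Lebesgue measure at least $\tau N/4$.

Put $f(t)=-\log\rho_\theta^t(w)$. This function is nondecreasing, and $0\le f\le(1-\tau)N$ by (b). Let $m_t$ be the law of $u=2^t(y'-w)$ under $d\rho_\theta(y')$, weighted by $e^{-u^2/2}$ and normalised. Then
$$f'(t)=\int u^2\,dm_t,\qquad 2^{f(t)-f(t-1)}=\int e^{3u^2/8}\,dm_t.$$
By Markov's inequality, $f'\le1-\tau/2$ on a subset of $[0,N]$ of measure at least $\tau N/2$. Also $\int_0^N(f(t)-f(t-1))\,dt\le N$, so $f(t)-f(t-1)\le4/\tau$ outside a set of measure $\tau N/4$.

Suppose that $t$ satisfies both bounds. The derivative of $h\mapsto S_t(\rho_\theta,w)(h)$ equals $-1$ plus the variance of the probability measure proportional to $e^{hu}dm_t(u)$. It is at most $-\tau/2$ at $h=0$. The exponential moment bound makes the next derivative $O_\tau(1)$ on $[-1,1]$. The first derivative is therefore at most $-\tau/4$ on a neighbourhood of zero depending only on $\tau$. This gives (3), because
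$$S_t(\rho_\theta,w+2^{-t}h)(u)=S_t(\rho_\theta,w)(u+h).$$

**Step 3: branching of $x$.** Put $m=\lceil12/\tau\rceil$, $K=\lfloor\tau N/(16m)\rfloor$ and $N'=mK$. Let $s$ range over $\{0,m,\dots,N'-m\}$.

Given $[x]_s$, fix a most likely value of $[x]_{s+m}$ under the original law, and call it the *favourite*. Its conditional probability is at least $2^{-m}$. Let $\mathcal A$ be the set of $s$ for which $[x]_{s+m}$ differs from the favourite by at least 2.

At most $6^K2^{\tau N'/2}\le2^{3\tau N'/4}$ values of $[x]_{N'}$ have $|\mathcal A|\le\tau K/2$. By (a),
$$Q(|\mathcal A|\le\tau K/2)\le N^32^{-\tau N'/4+\eta N}\le1/2$$
for small $\eta$ and large $N$. With $\mathcal T=[N',N-N']$, Step 2 gives $|\mathcal B\cap\mathcal T|\ge\tau N/8$. Hence
$$\sum_s\int_{\mathcal T}Q(s\in\mathcal A,\ t\in\mathcal B)\,dt\ge c_2N^2,\tag{4}$$
where $c_2=c_2(\tau)>0$. We set $\varepsilon=c_2/8$.

**Step 4: a second direction.** For $0\le l<N$, extend $Q$ to a law $Q_l$ by taking a conditionally independent copy $\theta'$ of $\theta$ given $(Z,[\theta]_l)$. Then $|\theta-\theta'|\le2^{-l}$.

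Apply (d) with $\psi_l$ the centre of a closed interval of radius $2^{-l-R}$ having maximal conditional $Q$-probability. This gives
$$\sum_lQ_l\big(|\theta-\theta'|\le2^{-l-R}\big)\le\varepsilon N+1.\tag{5}$$

Put $w'=w(Z,\theta')$. Under $Q_l$,
$$I(Z;\theta'\mid\theta)\le I(Z,\theta;\theta'\mid[\theta]_l)=I(Z;\theta'\mid[\theta]_l)\le I(Z;\theta).$$
Moreover, $I(Z;\theta)+(\mathbb E_Q\iota(Z)-H(Z))\le3\log N$, and both summands are nonnegative. Therefore
$$H(Z\mid\theta,\theta')\ge\mathbb E_Q\iota(Z)-6\log N.$$
Gibbs' inequality gives $H(w'\mid\theta,\theta')\le\mathbb E_Q\iota(w\mid\theta)$. Given $\theta'$, the variables $Z$ and $(x,w')$ determine each other. So (c) yields
$$\mathbb E_Q\iota(x)-H(x\mid w',\theta,\theta')\le2\eta N.$$
The left side is the mean relative entropy of the conditional law of $x$ given $(w',\theta,\theta')$ with respect to the original law of $x$.

Let $q_{s,l}$ be the conditional $Q_l$-probability of the favourite given $([x]_s,w',\theta,\theta')$. The chain rule and Pinsker's inequality give, for every $l$,
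$$\sum_sQ_l\big(q_{s,l}<2^{-m-1}\big)=O_\tau(\eta N).\tag{6}$$

**Step 5: a second point.** Fix an integer $m_1\ge1$ with $2^{1-m_1}\le c_1$. For each $s$ and $t\in\mathcal T$, put $l=\lceil t\rceil-s+m_1\in[0,N)$. Let $G_{s,t}$ be the event that
$$s\in\mathcal A,\qquad t\in\mathcal B,\qquad|\theta-\theta'|>2^{-l-R},\qquad q_{s,l}\ge2^{-m-1}.$$
For fixed $s$, each $l$ arises from a set of $t$ of measure at most one. Thus (4), (5) and (6) give, for small $\eta$,
$$\sum_s\int_{\mathcal T}Q_l(G_{s,t})\,dt\ge c_2N^2/2.$$

Take a conditionally independent copy $Z^*=(x^*,z^*)$ of $Z$ given $([x]_s,w',\theta,\theta')$, and put $w^*=w(Z^*,\theta)$. Since $w(Z^*,\theta')=w'$, the triangle inequality gives
$$\|S_t(\rho_\theta,w)-S_t(\rho_\theta,w^*)\|\le\mathcal E_t(Z,\theta)+\mathcal E_t(Z,\theta')+\mathcal E_t(Z^*,\theta')+\mathcal E_t(Z^*,\theta).\tag{7}$$
Each of the four pairs on the right has law $Q$. We also have
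$$\big|w^*-w-(\theta'-\theta)(x^*-x)\big|\le2^{1-N}.$$

Given any outcome in $G_{s,t}$, the variable $[x^*]_{s+m}$ is the favourite with probability at least $2^{-m-1}$. In that case $2^{-s-m}\le|x^*-x|\le2^{-s}$. For large $N$ it follows that
$$2^{-m_1-m-R-2}\le2^t|w^*-w|\le c_1.$$
By (3), the left side of (7) is then at least a constant $c_3=c_3(\tau,R)>0$.

Square (7), take expectations, integrate in $t$ and sum in $s$. By (2),
$$c_3^2\,2^{-m-2}c_2N^2\le48\eta N^2.$$
This is false for small $\eta$. ∎

## 4. Boxes aligned with a Furstenberg flag

In this section the $A_u$ satisfy (Z) but need not be contractions. Let $Y$ be independent of $\omega$, with compactly supported law $\nu$. For $a\in[0,\infty)^d$, put
$$\Phi(a)=\iota([O^{-1}Y]_a\mid\omega).$$
Thus $2^{-\Phi(a)}$ is the $\nu$-mass of a box containing $Y$, with sides of length about $2^{-a_p}$ along the columns of $O$. Let
$$\Delta=\{a:0\le a_1\le\dots\le a_d\le1\},\qquad\gamma_p(\beta)=\min\{\beta,d-p+1\}-\min\{\beta,d-p\}.$$
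The vector $\gamma(\beta)$ has the form $(0,\dots,0,*,1,\dots,1)$, and its entries sum to $\beta$.

**Theorem D.** *For every $\zeta>0$ there is $\delta>0$, depending only on $\zeta$ and the random walk, such that the following holds. If $\nu$ has local dimensions within $\delta$ of $\beta$, then almost surely*
$$\limsup_{N\to\infty}\frac1N\sup_{a\in N\Delta}|\Phi(a)-\gamma(\beta)\cdot a|\le\zeta.$$
*In particular, the limit is zero if $\nu$ is exact dimensional of dimension $\beta$.*

We first exclude linear behaviour with a slope of the wrong form. Let $\Gamma_\tau$ be the set of $\gamma\in[0,1]^d$ such that $\gamma_i\ge\tau$ and $\gamma_{i+1}\le1-\tau$ for some $i$.

**Proposition 3.** *For each $\tau\in(0,1)$ there is $\eta_\tau>0$, independent of $\nu$, such that almost surely the following holds. For every $C$, all large $N$, all integers $0\le n\le CN$ and all $\gamma\in\Gamma_\tau$,*
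$$\sup_{a\in N\Delta}|\Phi(n\mathbf 1+a)-\Phi(n\mathbf 1)-\gamma\cdot a|\ge\eta_\tau N.\tag{8}$$

*Proof.* It suffices to treat a fixed index $i$ in the definition of $\Gamma_\tau$.

**Step 1: reduction to one shear.** Put
$$h=\lfloor N/(2\kappa_i)\rfloor,\qquad M=\lfloor\kappa h/4\rfloor,\qquad G=\big\lceil\log\big(s_i(g_h)/s_{i+1}(g_h)\big)\big\rceil.$$
Then $M\asymp N$, $M\le N/8$ and $G=N/2+o(N)$. For $0\le k,k'\le M$, let
$$a(k,k')=(0,\dots,0,k,G+k',G+M,\dots,G+M),$$
with $k$ in position $i$. These vectors lie in $N\Delta$ for large $N$.

Let $\mathcal H$ consist of $\omega_1,\dots,\omega_h$ and the cell $[K_h^{-1}Y]_{n\mathbf 1+a(0,0)}$. Let $y^\circ$ be the lower corner of this cell, and put $y=2^n(K_h^{-1}Y-y^\circ)$. Define
$$x=2^{-M}[y_i]_M,\qquad z=2^{-M}[2^Gy_{i+1}]_M.$$
Let $\ell_0$ and $\ell_1$ be the inner products with the images under $\wedge^iK_h$ of $e_1\wedge\dots\wedge e_i$ and $e_1\wedge\dots\wedge e_{i-1}\wedge e_{i+1}$, respectively. With $v$ as in (R3), put
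$$\theta=2^G\ell_1(v)/\ell_0(v),\qquad w=z-2^{-M}[\theta x]_M.$$
The denominator is almost surely nonzero by (R3). Given $\mathcal H$, the pair $(x,z)$ is independent of $\omega$.

Let $T=O^{-1}K_h$. By (R2), its off-diagonal entries are at most $2^{-4M+o(N)}$ in modulus. The entries $T_{pq}$ with $q\le i<p$ are at most $2^{-G-4M+o(N)}$, except that $|T_{i+1,i}|\le2^{-G+o(N)}$.

In block form, the span of the first $i$ columns of $T^{-1}$ is the graph of $-T_{22}^{-1}T_{21}:\mathbb R^i\to\mathbb R^{d-i}$. The entry of this map from $e_i$ to $e_{i+1}$ is $2^{-G}\theta$. Hence $|\theta|\le2^{o(N)}$ and
$$2^{-G}\theta=-T_{i+1,i}/T_{i+1,i+1}+O(2^{-G-3M}).$$
Using $0\le y_p<2^{-a_p(0,0)}$, we obtain
$$\begin{aligned}(Ty)_p&=\pm y_p+O(2^{-2M})&&(p\le i),\\ (Ty)_{i+1}&=\pm(y_{i+1}-2^{-G}\theta y_i)+O(2^{-G-2M}),\\ (Ty)_p&=\pm y_p+O(2^{-G-2M})&&(p>i+1).\end{aligned}$$

By (R2), given $\omega$, the cell in $\mathcal H$ and $[O^{-1}Y]_{n\mathbf 1+a(0,0)}$ determine each other up to $2^{o(N)}$ possibilities. Given also that cell, the last display shows the same for $[O^{-1}Y]_{n\mathbf 1+a(k,k')}$ and $([x]_k,[w]_{k'})$. So almost surely, uniformly in $n\le CN$ and $k,k'\le M$,
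$$\Phi(n\mathbf 1+a(k,k'))-\Phi(n\mathbf 1+a(0,0))=\iota([x]_k,[w]_{k'}\mid\mathcal H,\theta)+o(N).\tag{9}$$

We will apply Lemma 2 on each atom of $\mathcal H$, with $M$ in place of $N$ and $\tau/2$ in place of $\tau$. Let $\varepsilon$ be the constant it provides.

**Step 2: the digits of $\theta$ are unpredictable.** We find $R$ and events $\Omega_N$, holding almost surely for all large $N$, such that (d) holds for every $E\subset\Omega_N$.

Let $\mathcal F_j$ be generated by $Y,\omega_1,\dots,\omega_j$. For $j\ge h$, put $\ell_0^j=\ell_0\circ\wedge^ig_j$ and $\ell_1^j=\ell_1\circ\wedge^ig_j$. Let $(f_j,f_j')$ be the Gram–Schmidt orthonormalisation of this pair. By (R3),
$$\theta=c_j+r_j\frac{f_j'(v_j)}{f_j(v_j)},\qquad r_j=2^G\frac{\|\ell_0^j\wedge\ell_1^j\|}{\|\ell_0^j\|^2}.$$
Here $c_j,r_j,f_j,f_j'$ are $\mathcal F_j$-measurable, and $v_j$ is independent of $\mathcal F_j$.

We have $1\le r_h<2$ and $|\log r_{j+1}-\log r_j|\le C_0$, where $C_0$ depends only on the matrices. Let $j(l)$ be the first $j\ge h$ with $r_j\le2^{-l}$. When this stopping time is finite,
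$$2^{-l-C_0}\le r_{j(l)}\le2^{-l}.\tag{10}$$
Next,
$$\|\ell_0^j\wedge\ell_1^j\|\le\|\wedge^ig_j\|^2\,\frac{s_{i+1}(g_j)}{s_i(g_j)},\qquad\|\ell_0^j\|\ge|\ell_0(v)|\,\|(\wedge^ig_j)v_j\|.$$
Since $|\ell_0(v)|\to1$, (R1) and (R3) give $r_{2h}\le2^{-N/2+o(N)}$. Thus $j(M)\le2h$ for all large $N$, almost surely.

Put $\Xi(\delta)=\sup_{\|f\|=1}\mathbb P(|f(v)|\le\delta)$. By (R3) and compactness, $\Xi(\delta)\to0$ as $\delta\to0$.

Fix functions $\psi_l$. Call $l$ a *hit* if $|\theta-\psi_l(x,z,[\theta]_l)|\le2^{-l-R}$. Suppose that $l$ is a hit and $j=j(l)<\infty$. For any integer $L\ge1$, either $|f_j(v_j)|\le1/L$ or $|\theta-c_j|\le L2^{-l}$. In the second case, $[\theta]_l$ is one of at most $2L+2$ values known at time $j$. Hence
$$|(f_j'-bf_j)(v_j)|\le2^{C_0-R}$$
for one of at most $2L+2$ numbers $b$ known at time $j$. Note that $\|f_j'-bf_j\|\ge1$.

A hit therefore forces $v_{j(l)}$ into an $\mathcal F_{j(l)}$-measurable subset $\mathcal Z_l$ of projective space. Use the metric $\min\|v\pm v'\|$ on unit representatives. The law of $v$ gives the $2\delta$-neighbourhood of $\mathcal Z_l$ mass at most
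$$\Xi(1/L+2\delta)+(2L+2)\,\Xi(2^{C_0-R}+2\delta).$$
Choose $L$, then $R$, so that this is at most $\varepsilon/8$ for all small $\delta$. Fix such a $\delta\le\varepsilon/8$ with $4\delta(C_0+1)h<\varepsilon M/2$ for large $N$.

Choose a function $\hat v$ of finitely many letters $\omega_1,\dots,\omega_{R'}$ with $\mathbb P(\operatorname{dist}(v,\hat v)>\delta)\le\delta$, and put $\hat v_j=\hat v(\sigma^j\omega)$. Let $\Omega_N$ be the event that $j(M)\le2h$ and that $\operatorname{dist}(v_j,\hat v_j)>\delta$ for at most $4\delta h$ indices $j\le2h$. By the ergodic theorem, $\Omega_N$ holds almost surely for all large $N$.

Let $H_l$ be the event that $j(l)<\infty$ and $\hat v_{j(l)}$ is within $\delta$ of $\mathcal Z_l$. Then $\mathbb P(H_l\mid\mathcal F_{j(l)})\le\varepsilon/4$. Fix an integer $R''>C_0(R'+1)$. We have $j(l+R'')\ge j(l)+R'$, so $H_l$ is $\mathcal F_{j(l+R'')}$-measurable.

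Apply Azuma's inequality on each residue class modulo $R''$. Given $\mathcal H$, with probability $1-O(e^{-cM})$, fewer than $\varepsilon M/2$ of the events $H_0,\dots,H_{M-1}$ occur. By (10), each $j$ equals $j(l)$ for at most $C_0+1$ values of $l$. So on $\Omega_N$ there are fewer than $\varepsilon M/2$ hits for which $H_l$ fails. This proves (d).

**Step 3: conclusion.** Let $\eta$ be given by Lemma 2. Let $E_{N,n}$ be the event that $\Omega_N$ and (a)–(c) hold, with information computed given $\mathcal H$. The lemma gives $\mathbb P(E_{N,n})\le M^{-3}$ for large $N$. By Borel–Cantelli, almost surely no $E_{N,n}$ with $n\le CN$ occurs once $N$ is large.

Suppose that (8) fails. Given $\theta$, the variable $[w]_0$ has $2^{o(N)}$ possible values. So (9) shows that, given $\mathcal H$ and up to errors of at most $3\eta_\tau N$,
$$\iota([x]_k)=\gamma_ik,\qquad\iota(w\mid\theta)=\gamma_{i+1}M,\qquad\iota(x,z)=(\gamma_i+\gamma_{i+1})M.$$
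For small $\eta_\tau$ these imply (a)–(c), a contradiction. ∎

*Proof of Theorem D.* For $F:[0,1]^d\to\mathbb R$ and $0\le c<c'\le1$, define the zoom
$$F^{c,c'}(a)=\frac{F(c\mathbf 1+(c'-c)a)-F(c\mathbf 1)}{c'-c}.$$
Let $\mathcal K$ be the class of functions $F$ such that:

* $F(0)=0$, and $F$ is nondecreasing and 1-Lipschitz in each variable;
* $F$ is submodular: $F(a\vee b)+F(a\wedge b)\le F(a)+F(b)$;
* $\sup_{a\in\Delta}|F^{c,c'}(a)-\gamma\cdot a|\ge\eta_\tau$ for all $c<c'$, all rational $\tau\in(0,1)$ and all $\gamma\in\Gamma_\tau$.

This class is compact in the uniform norm and is closed under zooms.

By the information rules, the functions $a\mapsto\Phi(Na)/N$ almost surely have the first two properties up to $o(1)$. So every subsequence has a uniformly convergent subsequence. By Proposition 3, each limit $F$ lies in $\mathcal K$. The hypothesis on $\nu$ gives $|F(c\mathbf 1)-\beta c|\le\delta$. By compactness of $\mathcal K\times[0,d]$, it suffices to prove the following.

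*Claim. If $F\in\mathcal K$ and $F(c\mathbf 1)=\beta c$ for all $c$, then $F(a)=\gamma(\beta)\cdot a$ on $\Delta$.*

For $0\le k<d$, put
$$\phi_k(c,c')=F(c\mathbf 1+(c'-c)e_{>k})-F(c\mathbf 1).$$
Submodularity gives $\phi_k(c,c'')\ge\phi_k(c,c')+\phi_k(c',c'')$ for $c\le c'\le c''$.

Given $a\in\Delta$, set $a_0=0$. Move from $0$ to $a$ by raising the last $d-k$ coordinates from $a_k$ to $a_{k+1}$, for $k=0,\dots,d-1$ in turn. During step $k$, the other coordinates lie between $0$ and $a_k$. Submodularity therefore gives
$$\sum_k\phi_k(a_k,a_{k+1})\le F(a)\le\sum_k\big(\phi_k(0,a_{k+1})-\phi_k(0,a_k)\big).\tag{11}$$

Fix $k$, and let $f_k=\inf_{c<c'}\phi_k(c,c')/(c'-c)$. Take a limit of zooms along intervals approaching this infimum. For the limit function, $\phi_k(0,1)=f_k$ and $\phi_k(c,c')\ge f_k(c'-c)$. Superadditivity forces $\phi_k(c,c')=f_k(c'-c)$ for all $c<c'$. This identity survives further zooms and limits.

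Repeat the procedure for each of the other indices. We obtain a function in $\mathcal K$ for which every $\phi_{k'}(c,c')$ is proportional to $c'-c$. By (11), it equals $\gamma\cdot a$ on $\Delta$, where $\gamma\in[0,1]^d$, $\sum_p\gamma_p=\beta$ and $\sum_{p>k}\gamma_p=f_k$.

The third property of $\mathcal K$ shows that $\gamma_i>0$ implies $\gamma_{i+1}=1$. Hence $\gamma=\gamma(\beta)$ and $f_k=\min\{\beta,d-k\}$. As $k$ was arbitrary, (11) gives $F(a)\ge\gamma(\beta)\cdot a$ for the original $F$.

For the reverse inequality, choose $r$ with $\gamma_p(\beta)=0$ for $p<r$ and $\gamma_p(\beta)=1$ for $p>r$. Then
$$F(a)\le F(a_r\mathbf 1)+\sum_{p>r}(a_p-a_r)=\gamma(\beta)\cdot a.\qquad∎$$

## 5. Proof of Theorem A

Let $X$ and $Y$ be independent, with laws $\mu$ and $\nu$. If $\nu$ is exact dimensional, the upper local dimension of $\mu*\nu$ at $X+Y$ is almost surely at most $\min\{d,\dim\mu+\dim\nu\}$. So it suffices to prove the last assertion of the theorem. Splitting $\nu$ into its restrictions to unit cubes, we may assume that it has compact support.

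Fix $\zeta>0$, take $\delta$ from Theorem D, and let $\nu$ have local dimensions within $\delta$ of $\beta$. Write $\gamma=\gamma(\beta)$ and
$$\dim\mu=r-1+\alpha,\qquad r\in\{1,\dots,d\},\quad\alpha\in[0,1].$$
Checking the cases $\beta\le d-r$, $d-r<\beta<d-r+1$ and $\beta\ge d-r+1$ gives
$$d_*:=\min\{d,\dim\mu+\beta\}=\min\{\beta,d-r\}+\min\{1,\alpha+\gamma_r\}+(r-1).\tag{12}$$
We obtain these three terms from three groups of coordinates.

**Step 1: coordinates in a window of scales.** Take a two-sided sequence $\omega$, independent of $Y$. Put
$$X=\lim_{j\to\infty}\varphi_{\omega_1}\circ\dots\circ\varphi_{\omega_j}(0),\qquad X_j=X(\sigma^j\omega).$$
Let $\mathcal G_j$ be generated by the letters up to time $j$, and write $\iota_j$ for information conditioned additionally on $\mathcal G_j$. With $c_*$ from Lemma 1, set
$$n=\lfloor\chi_rj\rfloor,\qquad h=\lfloor c_*j\rfloor,\qquad M=\lfloor\min\{1,\kappa\}h/4\rfloor.$$
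Here $\chi_r>0$, because the maps are contractions. Put
$$U=L_j^{-1}X_j,\qquad W=K_j^{-1}Y,\qquad S=D_jU+W.$$
Given $\mathcal G_j$, the vectors $U$ and $W$ are independent, and $S$ is the image of $X+Y$ under a fixed isometry.

Let $\tilde K=K_h$, and let $\tilde L$ be the right frame of $A_{\omega_{j-h+1}}\cdots A_{\omega_j}$. Call $a$ *admissible* if $0\le a_d\le j$ and $0\le a_p-a_{p+1}\le\kappa_pj$ for all $p<d$.

Almost surely there is a set $\mathcal J\subset\mathbb N$ of density one along which
$$\iota_j([U]_a)=a_1+\dots+a_{r-1}+\alpha a_r+o(j)\quad\text{uniformly for admissible }a,\tag{13}$$
$$\iota_j([W]_{n\mathbf 1+b})=\beta n+\gamma\cdot b+O(\zeta j)\quad\text{uniformly for }b\in M\Delta,\tag{14}$$
$$\tilde K,\tilde L\text{ are within }O(2^{-3M})\text{ of }K_j,L_j,\text{ up to the signs of columns.}\tag{15}$$

Indeed, the statements about $W$ and $\tilde K$ follow from Theorem D and (R2), for all large $j$.

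For the other statements, consider the walk $A_{\omega_0}^{-1}A_{\omega_{-1}}^{-1}\cdots A_{\omega_{1-j}}^{-1}$. It satisfies (Z) and is independent of $X$. Its left frame is the right frame of $A_{\omega_{1-j}}\cdots A_{\omega_0}$ in reverse order. Apply Theorem D and (R2) to this walk and the exact-dimensional measure $\mu$. We obtain the required statements with $\sigma^{-j}\omega$ in place of $\omega$.

To shift back, note that if $\epsilon_j(\omega)\to0$ almost surely, then $\epsilon_j(\sigma^j\omega)\to0$ along a set of density one, almost surely. This follows from the ergodic theorem applied to the events $\{\sup_{j\ge j_0}|\epsilon_j|>c\}$. Take $\epsilon_j$ to be the error in (13) divided by $j$, plus the indicator that the statement about $\tilde L$ fails, both evaluated at $\sigma^{-j}\omega$.

From now on, $\approx$ and $\gtrsim$ denote relations that hold up to $O(\zeta j)$, almost surely, for all large $j\in\mathcal J$. The implied constants depend only on the system defining $\mu$.

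**Step 2: splitting the information.** Put
$$a^0_p=\max\{\chi_r-\chi_p,0\}\,j,\qquad\mathcal C=([U]_{a^0},[W]_n),\qquad\Sigma=[S_r]_{n+M}.$$
The vectors $a^0$, $a^0+Me_r$ and $a^0+Me_{\le r}$ are admissible.

Given $\mathcal G_j$, the variable $\mathcal C$ determines $[X+Y]_n$ up to $2^{o(j)}$ possibilities. Also $S_p-W_p=O(2^{-n-M})$ for $p>r$. The information rules give
$$\iota([X+Y]_{n+M}\mid[X+Y]_n)\gtrsim\iota_j([S]_{n+M}\mid\mathcal C)\approx T_1+T_2+T_3,\tag{16}$$
where
$$\begin{aligned}T_1&=\iota_j([W_{>r}]_{n+M}\mid\mathcal C),\\T_2&=\iota_j(\Sigma\mid\mathcal C,[W_{>r}]_{n+M}),\\T_3&=\iota_j([S_{<r}]_{n+M}\mid\mathcal C,[W_{>r}]_{n+M},\Sigma).\end{aligned}$$

By independence and (14), $T_1\approx M\min\{\beta,d-r\}$.

In $T_3$, condition further on $[W]_{n+M}$ and $[U_r]_M$. These determine $\Sigma$ up to $2^{o(j)}$ possibilities. By independence and (13),
$$T_3\gtrsim\iota_j\big([U]_{a^0+Me_{\le r}}\mid[U]_{a^0+Me_r}\big)\approx(r-1)M.$$

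For $T_2$, we first remove the fine conditioning on $U$. Put
$$\mathcal C_0=([U_{<r}]_M,[W]_n,[W_{>r}]_{n+M}),\qquad\mathcal C_1=[U]_{a^0},\qquad\Psi=([U_r]_M,[W_r]_{n+M}).$$
Then $T_2=\iota_j(\Sigma\mid\mathcal C_0,\mathcal C_1)$. By (13) and (14),
$$\iota_j(\Psi\mid\mathcal C_0,\mathcal C_1)\approx(\alpha+\gamma_r)M\approx\iota_j(\Psi\mid\mathcal C_0).$$
Since $\Psi$ determines $\Sigma$ up to $2^{o(j)}$ possibilities,
$$\begin{aligned}T_2&\approx\iota_j(\Psi\mid\mathcal C_0,\mathcal C_1)-\iota_j(\Psi\mid\Sigma,\mathcal C_0,\mathcal C_1)\\&\gtrsim\iota_j(\Psi\mid\mathcal C_0)-\iota_j(\Psi\mid\Sigma,\mathcal C_0)\approx\iota_j(\Sigma\mid\mathcal C_0).\end{aligned}$$

**Step 3: the critical coordinate.** We show that
$$\iota_j(\Sigma\mid\mathcal C_0)\gtrsim M\min\{1,\alpha+\gamma_r\}.\tag{17}$$
Put $\tilde U=\tilde L^{-1}X_j$, $\tilde W=\tilde K^{-1}Y$, and
$$\tilde{\mathcal C}=([\tilde U_{<r}]_M,[\tilde W]_n,[\tilde W_{>r}]_{n+M}),\qquad P=(\tilde U_r,2^n\tilde W_r).$$
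Let $\lambda$ be the law of $P$ given $\tilde{\mathcal C}$ and $\mathcal G_j$. Its support has bounded diameter. Neither $P$ nor $\lambda$ depends on the *middle letters* $\omega_{h+1},\dots,\omega_{j-h}$.

Let $\tilde\xi$ be the flag spanned by the columns of $\tilde L$, and put $t=2^nJ_r(g_j,\tilde\xi)$. By (15), for every $k$,
$$\|(\wedge^kg_j)(\tilde Le_1\wedge\dots\wedge\tilde Le_k)\|=(1+O(2^{-3M}))\,\|\wedge^kg_j\|.$$
Hence $t=(1+O(2^{-3M}))\,2^ns_r(g_j)=2^{o(j)}$.

By (15), $\tilde U$ agrees with $U$ up to coordinate signs and an error $O(2^{-3M})$. Given $[W]_n$, the vector $\tilde W$ agrees with $W$ up to coordinate signs, a known translation and an error $O(2^{-n-3M})$. Thus, for a $\mathcal G_j$-measurable choice of sign,
$$\iota_j(\Sigma\mid\mathcal C_0)\approx\iota_j([\pm tP_1+P_2]_M\mid\tilde{\mathcal C})\ge-\log\Theta^\pm,\tag{18}$$
where
$$\Theta^\pm=\lambda\{P':|\pm t(P_1-P_1')+(P_2-P_2')|\le2^{-M}\}.$$

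The same comparison, with (13) and (14), gives $\iota_j([P]_m\mid\tilde{\mathcal C})\approx(\alpha+\gamma_r)m$ for $0\le m\le M$. By (1) and Borel–Cantelli, there is a constant $C$ such that, for large $j\in\mathcal J$,
$$\lambda(B(P,2^{-m}))\le2^{-(\alpha+\gamma_r)m+C\zeta j}\qquad(0\le m\le M).\tag{19}$$
The event (19) does not depend on the middle letters. We now average over those letters, as in Kaufman's proof of Marstrand's theorem [K].

Fix everything except the middle letters, and let $u=P-P'$ with $P'\in\operatorname{supp}\lambda$. We claim that
$$\mathbb P\big(|\log t|\le\zeta j,\ |\pm tu_1+u_2|\le2^{-M}\big)\le2^{O(\zeta j)}\min\{1,2^{-M}/|u|\}.\tag{20}$$
This is trivial if $|u|\le2^{-M+\zeta j+3}$. Otherwise, the event forces $|u_2|\ge2^{-\zeta j}|u|/4\ge2^{1-M}$. It then confines $\ln t$ to an interval of length $O(2^{\zeta j-M}/|u|)$. Since $|u|$ is bounded and $M\le h$, Lemma 1 gives (20).

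Integrate (20) in $P'$, splitting into dyadic annuli around $P$. The expectation of $\Theta^\pm$, restricted to the event that (19) holds and $|\log t|\le\zeta j$, is at most
$$2^{O(\zeta j)}\sum_{m=0}^M2^{m-M}2^{-(\alpha+\gamma_r)m}\le2^{-M\min\{1,\alpha+\gamma_r\}+O(\zeta j)}.$$
Apply Markov's inequality and Borel–Cantelli for both signs. Together with (18), this proves (17).

**Step 4: combining windows.** Put $\mathcal I(k)=\iota([X+Y]_k)$, a nondecreasing function of $k$. By (12), (16) and the bounds on $T_1,T_2,T_3$,
$$\mathcal I(n+M)-\mathcal I(n)\ge(d_*-C\zeta)M$$
for all large $j\in\mathcal J$.

Let $\ell=\liminf_k\mathcal I(k)/k$, which is almost surely at most $d$. Let $c\in(0,1)$ be the limit of $M/(n+M)$. Since $\mathcal J$ has density one, for each large $k$ there is $j\in\mathcal J$ with $k-o(k)\le n+M\le k$. Therefore
$$\ell\ge(1-c)\ell+c(d_*-C\zeta).$$
Thus $\ell\ge d_*-C\zeta$ almost surely, so $\dim_H(\mu*\nu)\ge d_*-C\zeta$. Taking $\zeta=\varepsilon/C$ completes the proof. ∎

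## 6. Consequences and sharpness

*Proof of Corollary B.* Part 1 follows from Theorem A by induction, starting with the factor that may fail (Z).

For part 2, we may assume that $\pi$ is an orthogonal projection. Let $\nu$ be normalised Lebesgue measure on a ball in $\ker\pi$. If $\pi\mu(E)>0$, then $(\mu*\nu)(\pi^{-1}E)>0$. Theorem A gives
$$\dim_HE+d-k\ge\min\{d,\dim\mu+d-k\}.$$
So $\dim_H\pi\mu\ge\min\{k,\dim\mu\}$. The upper local dimension of $\pi\mu$ is almost everywhere at most this number.

For part 3, put $\beta=\dim_HE$. For every $\delta>0$, Frostman's lemma gives a measure on $E$ with lower local dimension at least $\beta-\delta$. Its upper local dimension is almost everywhere at most $\dim_PE=\beta$. The last assertion of Theorem A gives the lower bound. The upper bound follows from $\dim_H(K\times E)\le\dim_HK+\dim_PE$. ∎

*Proof of Proposition C.* Put $q=1000$ and
$$A=\frac1q\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad B=\frac1q\begin{pmatrix}1&1\\1&2\end{pmatrix}.$$
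Let $\mu$ be generated by the maps $Ax$, $Ax+e_1$ and $Bx+e_2$, with equal weights. This system is strongly separated. The matrices are positive and have no common eigenline, so it is dominated and satisfies (Z).

All singular values of $A$ and $B$ lie between $1/(3q)$ and $\rho=3/q$. Hence $s=\dim\mu$ satisfies $\log3/\log3000\le s<1$. In particular, $2\rho^s<1$.

Let $Y\in[0,1]^2$ have independent uniform base-$q$ digits, except that the digits in the positions $(n_l,2n_l]$ are zero. If $(n_l)$ increases fast enough, the law $\nu$ of $Y$ has $\dim_H\nu=1$.

Put $n=n_l$ and $\delta=q^{-2n}$. We have $X-g_nX_n\in q^{-n}\mathbb Z^2$, and $Y$ is within $O(\delta)$ of the same lattice. The matrix $g_n$ takes at most $2^n$ values, each of norm at most $\rho^n$.

By exact dimensionality of $\mu$, we may choose $(n_l)$ so that, with probability at least $1-2^{-l}$, the point $X_n$ lies in a fixed union of $(\rho^n/\delta)^{s+o(1)}$ balls of radius $\delta/\rho^n$. Hence, almost surely for all large $l$, the point $X+Y$ lies in a fixed union of
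$$O(q^{2n})\,2^n(\rho^n/\delta)^{s+o(1)}=\delta^{-1-s-o(1)}(2\rho^s)^n$$
balls of radius $O(\delta)$. Since $2\rho^s<1$, it follows that $\dim_H(\mu*\nu)<1+s<2$. ∎
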